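\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\bT}{{\bf T}}
\newcommand{\les}{\lessapprox}
\newcommand{\ges}{\gtrapprox}

\begin{document}

\title{A sharp local smoothing estimate and the wave equation in even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local smoothing estimates for Fourier integral operators with cinematic curvature in every dimension $n\ge4$. They settle the remaining, even-dimensional, cases of two conjectures of Beltran, Hickman and Sogge: one for general operators, and one for the wave equation on compact manifolds.
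\end{abstract}
\maketitle

\section{Introduction}

Write $z=(x,t)\in\R^n\times\R$, and consider
$$
\mathcal Ff(z)=\int_{\R^n}e^{i\phi(z,\omega)}a(z,\omega)\widehat f(\omega)\,d\omega .
$$
Here $a$ is a symbol of order zero with compact support in $z$. The phase $\phi$ is real, smooth for $\omega\ne0$, and homogeneous of degree one in $\omega$. We assume the \emph{cinematic curvature} conditions at each point $(z,\omega_0)$ of the conic support of $a$:
\begin{itemize}
\item[(H1)] $\partial_z\partial_\omega\phi(z,\omega_0)$ has rank $n$;
\item[(H2)] if $v\in\R^{n+1}$ spans its kernel, then the Hessian of $\omega\mapsto v\cdot\partial_z\phi(z,\omega)$ at $\omega_0$ has rank $n-1$.
\end{itemize}
The \emph{index} of a quadratic form is the smaller of the numbers of its positive and negative eigenvalues. The index of the Hessian in (H2) is locally constant. We suppose that it is constant and call it $d$. Put
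$$
p_{n,d}=2+\frac8{3n-2-2d}\quad(n\text{ even}),\qquad
p_{n,d}=2+\frac8{3n-3-2d}\quad(n\text{ odd}).
$$
Our main result is the following.

\begin{theorem}\label{thm1}
Let $n\ge4$ and $p_{n,d}\le p<\infty$. Then
\begin{equation}\label{ls}
\|\mathcal Ff\|_{L^p(\R^{n+1})}\le C_\alpha\|f\|_{W^{\alpha,p}(\R^n)}
\quad\text{for all }\ \alpha>\alpha_p:=(n-1)\Big(\frac12-\frac1p\Big)-\frac1p .
\end{equation}
\end{theorem}

Thus averaging in time gains almost $1/p$ derivatives over the fixed-time estimate, which is the largest possible gain. The exponent $p_{n,d}$ is the one that Hickman and Iliopoulou \cite{HI} found to be sharp for H\"ormander-type operators on $\R^n$ of the same signature.

Local smoothing was introduced by Sogge \cite{So} and was extended to variable coefficients in \cite{MSS}. Theorem \ref{thm1} was motivated by two conjectures of Beltran, Hickman and Sogge \cite{BHS,BHS2}.

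\begin{conjecture}\label{conj1}
Under (H1) and (H2), the estimate \eqref{ls} holds for $p\ge\frac{2(n+1)}{n-1}$ if $n$ is odd, and for $p\ge\frac{2(n+2)}n$ if $n$ is even.
\end{conjecture}

\begin{conjecture}\label{conj2}
If moreover $d=0$, then \eqref{ls} holds for $p\ge\frac{2(3n+1)}{3n-3}$ if $n$ is odd, and for $p\ge\frac{2(3n+2)}{3n-2}$ if $n$ is even.
\end{conjecture}

Neither range can be enlarged \cite{BHS,BHS2}. By the examples of Minicozzi and Sogge \cite{MS}, the second is optimal even for wave equations on compact manifolds.

For $n=2$ both conjectures were proved by Gao, Liu, Miao and Xi \cite{GLMX}, following Guth, Wang and Zhang \cite{GWZ}. The range $p\ge\frac{2(n+1)}{n-1}$ was obtained for all $n$ in \cite{BHS}, which gives Conjecture \ref{conj1} for odd $n$. Gan, He, Li and Wu \cite{GHLW} proved Conjecture \ref{conj2} for odd $n$. For even $n\geq4$ they obtained estimates which stop short of the conjectured exponent.

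Since $d\le n/2-1$ for even $n$, Theorem \ref{thm1} proves both conjectures in all the remaining dimensions. In particular we obtain the following.

\begin{theorem}\label{thm2}
Let $(M,g)$ be a smooth compact Riemannian manifold without boundary, of even dimension $n\ge4$. If $\frac{2(3n+2)}{3n-2}\le p<\infty$ and $\alpha>\alpha_p$, then
$$
\big\|e^{it\sqrt{-\Delta_g}}f\big\|_{L^p(M\times[1,2])}\lesssim\|f\|_{W^{\alpha,p}(M)} .
$$
\end{theorem}

Indeed, modulo smoothing operators and in suitable local coordinates, the propagator is a finite sum of operators $\mathcal F$ with $d=0$; see \cite{MSS,BHS}.

We now describe the proof. Decoupling reduces the problem to bounding the number of curved planks through a point. Our plan for that bound loosely resembles an argument in Li's paper \cite{Li}, where the wave packets crossing a hypersurface cannot be handled by induction on scales. Li keeps the same packets, follows them through nested cubes, and sorts them by the dyadic size of an angle, with the size of the cube matched to the angle. Each class is estimated through the number of its directions and the time that a packet spends in it. Only the extreme classes matter.

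We follow one family of planks through boxes of all lengths and apertures. If a box sees few directions, we pass to a narrower one. If it sees many, the planks cross each other's wave fronts, and we estimate them directly. A maximum principle shows that only the longest boxes matter. These wave fronts are loosely analogous to Li's algebraic hypersurface.

Several ideas are borrowed. The boxes are the wave envelopes of \cite{GWZ}. Their combination with refined decoupling and a two-ends reduction is from \cite{GHLW}, which builds on \cite{WW}. The pigeonholing in Section \ref{sec2} follows the proof of refined decoupling in \cite{GIOW}. The use of entropy at many scales is in the spirit of \cite{HS}. We also use the projection arguments of Kaufman \cite{Ka} and Falconer \cite{Fa}, and Bourgain's bush argument \cite{Bo}. The new steps are Lemma \ref{proj} and Proposition \ref{main}.

\section{Proof of Theorem \ref{thm1}}\label{sec2}

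\subsection{Reductions and a decoupling theorem}
Put
$$
N=n-1,\qquad k=\lfloor N/2\rfloor,\qquad B=N-\tfrac{k+d}2 .
$$
Then $p_{n,d}=2+2/B$ and $2\le N-k\le k+1$.

We make a Littlewood--Paley decomposition, use a partition of unity, rotate, expand the symbol in a Fourier series in $z$, and rescale. This leaves
$$
u(z)=\int e^{i\varrho\Phi(z,\xi)}\chi(\omega)\widehat f(\omega)\,d\omega,
\qquad \omega=\varrho(\xi,1),\qquad \Phi(z,\xi)=R\phi\big(z/R,(\xi,1)\big).
$$
Here $\chi$ lies in a bounded subset of $C^\infty$ and is supported where $1\le\varrho\le2$ and $|\xi|\le c$. The constant $c$ is small, and $\partial_x\partial_\omega\phi$ is invertible. We must show that the $L^p$ norm of $u$ on $B(0,cR)$ is at most $C_\e R^{N(1/2-1/p)+\e}\|f\|_p$.

The part of $f$ outside $B(0,CR)$ is negligible. Up to negligible errors, both $f$ and $u$ split into $O(\log R)$ dyadic level sets. So we may suppose that $|f|\le1$, and that $|u|\ge\lambda\ge R^{-C}$ on a $1$-separated set $X\subset B(0,cR)$. Take any sequence of such data with $R\to\infty$, and fix a small $\e>0$. It suffices to prove, along a subsequence, that
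\begin{equation}\label{goal}
\lambda^p\,\#X\les R^{N(p/2-1)+C\e}\|f\|_2^2 .
\end{equation}
The symbols $\les$ and $\approx$ allow a factor $R^{o(1)}$, and $C$ does not depend on $\e$.

Let $J=J(R)\to\infty$, and set
$$
K=\lfloor R^{1/(J+3)}\rfloor,\qquad r_j=K^{j+2}\quad(0\le j\le J).
$$
Then $K\approx1$ and $R\les r_J\le R/K$. We let $J$ grow so slowly that the constants depending on $J$ and the powers of $\log R$ which occur below are $K^{o(1)}$.

\begin{theorem}[Bourgain--Demeter]\label{dec}
Let $Q$ be a nondegenerate quadratic form on $\R^N$ of index $d$, and let $q=2+\frac4{N-d}$. Let the points $\xi_\theta$ be bounded and $K^{-1/2}$-separated. Suppose that $\widehat{F_\theta}$ is supported within $O(K^{-1})$ of
$\{\varrho(1,\xi,Q(\xi)):\varrho\sim1,\ |\xi-\xi_\theta|\lesssim K^{-1/2}\}$. Then, locally uniformly in $Q$,
$$
\Big\|\sum_\theta F_\theta\Big\|_q\le K^{\frac d2(\frac12-\frac1q)+o(1)}\Big(\sum_\theta\|F_\theta\|_q^2\Big)^{1/2}.
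$$
\end{theorem}

For the graph of $Q$ this is in \cite{BD} when $d=0$, and it is the $\ell^2$ decoupling theorem of \cite{BD2} in general. The conical form follows by the Pramanik--Seeger iteration, as in \cite[Section 8]{BD}. Namely, restrict $\varrho$ to an interval of length $K^{-\eta}$. After rescaling, each sector is then within $O(K^{-\eta})$ of a cylinder over the graph, so its aperture can be reduced by a factor $K^{\eta/2}$. Repeat this $1/\eta$ times.

\subsection{Boxes}
Fix $\xi_0$. By (H1), the functions $w=\Phi(z,\xi_0)$, $y=\nabla_\xi\Phi(z,\xi_0)$ and $t$ are bi-Lipschitz coordinates. An \emph{$(r,\sigma)$-box} of direction $\xi_0$ is the preimage of a half-open lattice unit cube under $z\mapsto(w/r\sigma^2,\,y/r\sigma,\,t/r)$. Given a base point $z_0$, normally the corner of a box, we use the normalized variables
$$
z'=\Big(\frac{w-w_0}{r\sigma^2},\frac{y-y_0}{r\sigma},\frac{t-t_0}r\Big),\qquad \xi'=\frac{\xi-\xi_0}\sigma .
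$$
The next lemma is the usual normal form; compare \cite{BHS}.

\begin{lemma}\label{normal}
Let $r\le R/K$. For bounded $z'=(w',y',t')$ and $\xi'$,
$$
\Phi(z,\xi)-\Phi(z_0,\xi)=r\sigma^2\big(\Lambda(z',\xi')+\mathcal E(z',\xi')\big),\qquad
\Lambda(z',\xi')=w'+y'\cdot\xi'+t'Q(\xi').
$$
Here $Q$ lies in a fixed compact set of nondegenerate forms of index $d$, and $|\partial_{\xi'}^\alpha\mathcal E|\le C_\alpha(\sigma+r/R)$.
\end{lemma}

\begin{proof}
By Taylor's formula, $\Phi(z,\xi)=w+\sigma y\cdot\xi'+R\sigma^2\langle\mathsf m(z/R,\xi)\xi',\xi'\rangle$ with a smooth matrix $\mathsf m$. Moreover
$$
R\,\mathsf m(z/R,\xi)-R\,\mathsf m(z_0/R,\xi)=(t-t_0)\,\partial_t\mathsf m(z_0/R,\xi_0)+O(r\sigma+r^2/R),
$$
and the error obeys the same bound after differentiation in $\xi'$. The derivative $\partial_t$ is taken at fixed $(w,y)$, hence along the vector $v$ of (H2). So $\partial_t\mathsf m$ is nondegenerate of index $d$.
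\end{proof}

Put $g=\Phi(z,\cdot)-\Phi(\tilde z,\cdot)$. We call $(z,\xi)$ and $(\tilde z,\tilde\xi)$ \emph{$(r,\sigma)$-close} if
\begin{equation}\label{close}
|\xi-\tilde\xi|\les\sigma,\qquad|t-\tilde t|\les r,\qquad|\nabla g(\xi)|\les r\sigma,\qquad|g(\xi)|\les r\sigma^2 .
\end{equation}
In this case $|\nabla^2g|\les r$. So the last two bounds persist when $\xi$ is moved by $\les\sigma$.

\subsection{Wave packet decomposition}
For each $j$, take a smooth partition of unity in $\xi$ adapted to the lattice cubes of side $r_j^{-1/2}$. A \emph{cap} $\theta$ of level $j$ is a choice of one function from each of the partitions $0,\dots,j$, whose product $\chi_\theta$ is not zero. Let $\xi_\theta$ be the center of the last cube. The caps of one level overlap at most $C^J$ times, and $\chi_\theta$ is the sum of the $\chi_{\theta'}$ over the children $\theta'$ of $\theta$.

A \emph{plank} $T$ of level $j$ is a cap $\theta$ of level $j$ together with an $(r_j,r_j^{-1/2})$-box of direction $\xi_\theta$. With $z_T$ the corner of the box, define
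$$
a(T)=\sup_b\Big|\int e^{i\varrho\Phi(z_T,\xi)}\,b(\varrho,\xi')\,\chi_\theta(\xi)\chi(\omega)\widehat f(\omega)\,d\omega\Big| .
$$
The supremum is over all $b$ with $|\partial^\alpha b|\le C_\alpha$, for large fixed constants $C_\alpha$. We allow a family of planks to contain $O(1)$ labelled copies of each plank.

\begin{lemma}\label{size}
Let $\bT$ be a family of planks of level $j$ with $a(T)\ge A\ge R^{-C}$, and let $r=r_j$.
\begin{itemize}
\item[(a)] $A^2r^{N/2}\#\bT\les(R/r)\|f\|_2^2$.
\item[(b)] If $r^{-1/2}\les\sigma\le1$ and all the pairs $(z_T,\xi_\theta)$ are $(r,\sigma)$-close to one pair $(z_0,\xi_0)$, then $A^2\#\bT\les(R/r)^N(r\sigma^2)^{1+N/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Choosing $b$ nearly optimally, we have $A\lesssim|\langle f,\varphi_T\rangle|$, where $\widehat{\varphi_T}$ is the conjugate of $e^{i\varrho\Phi(z_T,\xi)}b\chi_\theta\chi$. Suppose that $T$ and $\tilde T$ have the same cap and time interval, and that their lattice labels differ by $v\in\Z^n$. Then
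$$
\Phi(z_T,\xi)-\Phi(z_{\tilde T},\xi)=v\cdot(1,\xi')+O(r^{-1/2}|v|)
$$
in $C^\infty$. Hence $|\langle\varphi_T,\varphi_{\tilde T}\rangle|\lesssim r^{-N/2}\langle v\rangle^{-2n}$. By Schur's test,
\begin{equation}\label{bessel}
\sum_T|\langle f,\varphi_T\rangle|^2\les r^{-N/2}\|f\|_2^2
\end{equation}
for the planks over one time interval. This proves (a).

For (b), cut each cap into pieces of size $R^{-1/2}$. Integration by parts shows that $\varphi_T$ is negligible outside the union, over $|\xi-\xi_0|\les\sigma$, of the plates
$$
\{x:|g(\xi)|\les1,\ |\nabla g(\xi)|\les R^{1/2}\},\qquad g(\xi)=\Phi(z_T,\xi)-x\cdot(\xi,1).
$$
Let $\sigma_1=\sigma(r/R)^{1/2}$. Replace $z_T$ by $z_0$, and then replace $\xi$ by the nearest point of $\sigma_1\Z^N$. The two bounds become $|g|\les R\sigma_1^2$ and $|\nabla g|\les R\sigma_1$. So all the plates lie in one set $Z$ with
$$
|Z|\les(\sigma/\sigma_1)^N(R\sigma_1)^NR\sigma_1^2=(R\sigma)^Nr\sigma^2 .
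$$
Apply \eqref{bessel} to $f1_Z$ and use $|f|\le1$.
\end{proof}

A \emph{block} of level $j$ is a cap $\theta$ of level $j$ together with a $(Kr_j,r_j^{-1/2})$-box of direction $\xi_\theta$. Each plank of level $j$ lies in exactly one block with the same cap.

\begin{lemma}\label{step}
Let $j<J$, and let $\bT_j$ be a family of planks of level $j$ with $a(T)\ge A_j\ge R^{-C}$. There are a set $\mathcal B_j$ of blocks and numbers $M_j\le K$, $m_j$, $\mu_j$, $P_j$, $A_{j+1}$ with the following properties.
\begin{itemize}
\item Each block contains $M_jm_j$ chosen planks of $\bT_j$, its \emph{inputs}. There are exactly $m_j$ of them over each of $M_j$ time intervals. Also $M_jm_j\#\mathcal B_j=K^{o(1)}\#\bT_j$.
\item Each block has $\mu_jP_j$ \emph{outputs}. These are planks of level $j+1$ with $a(T)\ge A_{j+1}$. They lie over the time interval of the block and in a bounded dilate of it. There are exactly $P_j$ of them for each of $\mu_j$ children of its cap.
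\item If $\psi_j$ is defined by $K^{1-\psi_j}=A_j^2M_jm_j/(A_{j+1}^2\mu_jP_jK^{N/2})$, then
\begin{equation}\label{two}
K^{1-\psi_j}\le K^{o(1)}M_j,\qquad A_j^2\le K^{\frac d2+\frac{N-d}2\psi_j+o(1)}\mu_jA_{j+1}^2 .
\end{equation}
\end{itemize}
The outputs, labelled by their blocks, form a family $\bT_{j+1}$.
\end{lemma}

\begin{proof}
The inputs are chosen by dyadic pigeonholing. Fix a block with cap $\theta$ and corner $z_0$. Use the coordinates $(\mathbf x,\mathbf t)=Kz'\in\R^n\times\R$, in which the inputs are unit cubes. By Lemma \ref{normal}, on a bounded dilate of the block,
\begin{equation}\label{model}
\Phi(z,\xi)=\Phi(z_0,\xi)+\Lambda((\mathbf x,\mathbf t),\xi')+O(1)
\end{equation}
in $C^\infty$ as a function of $\xi'$. Here we used $K(r_j^{-1/2}+Kr_j/R)\le2$. Put
$$
F(\mathbf x,\mathbf t)=\int e^{i\varrho\Lambda((\mathbf x,\mathbf t),\xi')}e^{i\varrho\Phi(z_0,\xi)}\chi_\theta\chi\widehat f\,d\omega .
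$$
The error in \eqref{model} can be absorbed in the amplitude. So each input $T$, with corner $(\mathbf x_T,\mathbf t_T)$, has a function $\kappa_T$ in a bounded set of Schwartz functions such that
$$
\ell(F)\ge A_jM_jm_j,\qquad\text{where }\ \ell(F):=\sum_T\int F(\mathbf x,\mathbf t_T)\kappa_T(\mathbf x_T-\mathbf x)\,d\mathbf x .
$$

Write $F=\sum F_{\theta'}$, summed over the children of $\theta$. The Fourier transform of $F_{\theta'}(\cdot,0)$ lies in a box with one side $\sim1$ and $N$ sides $\sim K^{-1/2}$. A Fourier series on this box gives
$$
F_{\theta'}=\sum_{\mathbf x}F_{\theta'}(\mathbf x,0)\,\Psi_{\theta',\mathbf x},
$$
where $\mathbf x$ runs over a dual lattice. The $\Psi_{\theta',\mathbf x}$ are the standard wave packets for the cone over $Q$. They have height $O(1)$ and, for $|\mathbf t|\le K$, decay rapidly away from a $1\times K^{1/2}\times\dots\times K^{1/2}\times K$ plank. The terms with $|\mathbf x|>CK$ contribute negligibly to $\ell(F)$.

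To each remaining term attach the plank $T'$ with cap $\theta'$ which contains $(\mathbf x,0)$. By \eqref{model} and Lemma \ref{normal}, $a(T')\ge|F_{\theta'}(\mathbf x,0)|$. Any plank arises $O(1)$ times in this way, all blocks included.

We pigeonhole the size of the coefficients and the number of terms for each cap. This gives outputs such that, for some unimodular constants,
$$
A_jM_jm_j\le K^{o(1)}A_{j+1}\,\ell(F^*),\qquad F^*=\sum_{\rm outputs}c_{\theta',\mathbf x}\Psi_{\theta',\mathbf x}.
$$
One more pigeonholing makes $A_{j+1},\mu_j,P_j$ independent of the block.

For $0\le\mathbf t\le K$, orthogonality gives $\|F^*(\cdot,\mathbf t)\|_2^2\lesssim\mu_jP_jK^{N/2}$. Only $M_j$ times $\mathbf t_T$ occur. By Cauchy--Schwarz,
$$
\ell(F^*)^2\lesssim M_jm_j\cdot M_j\mu_jP_jK^{N/2},
$$
which is the first inequality in \eqref{two}.

Next multiply $F^*$ by $\eta(\mathbf t/K)$, where $\eta$ is a Schwartz function with compact Fourier support and $\eta\ge1$ on $[0,1]$. The inequalities of H\"older and Plancherel--P\'olya, and Theorem \ref{dec}, give
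$$
\ell(F^*)\le(M_jm_j)^{1-\frac1q}\,K^{\frac d2(\frac12-\frac1q)+o(1)}\mu_j^{\frac12}\big(P_jK^{1+N/2}\big)^{\frac1q}.
$$
Therefore $(A_j/A_{j+1})^{q-2}\le K^{\psi_j+o(1)}(K^{d/2}\mu_j)^{q/2-1}$. This is the second inequality.
\end{proof}

\subsection{Application of the decomposition}\label{appl}
There are $\les1$ caps of level $0$, and a plank of level $0$ contains $\les1$ points of $X$. So we can start with a family $\bT_0$ for which $A_0\approx\lambda$ and $\#\bT_0\approx\#X$. Apply Lemma \ref{step} for $j=0,\dots,J-1$. By \eqref{two}, $A_{j+1}\ge K^{-C}A_j$, so its hypothesis is preserved.

Let $s_j=j\log_RK$ and $G_j=\sum_{i<j}(1-\psi_i)\log_RK$. The definition of $\psi_i$ gives
$$
\lambda^2\#X\approx R^{G_j}A_j^2r_j^{N/2}\#\bT_j .
$$
Choose $l$ to maximize $G_j-\e s_j$ subject to $s_j\le1-\e$. After passing to a subsequence, $s_l\to S$ and $G_l\to G$, and
$$
\Gamma(s)=\lim\sum_{s_j<s}\log_RM_j
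$$
exists for all $s$. This function is nondecreasing and $1$-Lipschitz. By \eqref{two} and the choice of $l$,
\begin{equation}\label{ends}
0\le G\le\Gamma(S)\le S,\qquad\Gamma(S)-\Gamma(s)\ge\e(S-s)\quad(0\le s\le S),
\end{equation}
and $G_J\le G+2\e+o(1)$. Put $A=A_l$ and $\mu=\prod_{j<l}\mu_j$. Lemma \ref{size}(a) at level $J$ and \eqref{two} give
\begin{equation}\label{sum}
\lambda^2\#X\les R^{G+2\e}\|f\|_2^2,\qquad\lambda^2\les R^{\frac d2S+\frac{N-d}2(S-G)}\mu A^2 .
\end{equation}

\begin{proposition}\label{main}
We have $\mu A^2\les R^{N(1-S)+\frac k2S+(S-\Gamma(S))+C\e}$.
\end{proposition}

The proposition is proved in Section \ref{sec5}. Assume it for now. Since $N-k\ge2$, we have $\frac{N-d}2+1\le B$. Hence
$$
\lambda^2\les R^{N(1-S)+(N-B)S+B(S-G)+C\e}=R^{N-BG+C\e}.
$$
Raise this to the power $p/2-1\ge1/B$, and multiply by the first inequality in \eqref{sum}. As $G\ge0$, we get \eqref{goal}. Theorem \ref{thm1} follows.

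\section{Geometric lemmas}\label{sec3}

In this section $\delta\to0$ along a sequence. Logarithms are to the base $1/\delta$, and $\les$ allows a factor $\delta^{-o(1)}$. The form $Q$ ranges over a compact set of nondegenerate forms on $\R^N$. We call $\Theta$ a \emph{$\nu$-measure} if it has mass at most one and $\Theta(B_\rho)\les\rho^\nu$, uniformly over balls of radius $\rho\ge\delta$.

\begin{lemma}\label{trans}
Let $\Theta$ be a $\nu$-measure on a bounded subset of $\R^N$, with $\nu>k$. For each fixed $\gamma\in(0,1)$,
$$
(\Theta\times\Theta)\{|Q(\xi-\xi_0)|\le\delta^\gamma\}=o(1).
$$
\end{lemma}

\begin{proof}
By H\"older's inequality, it suffices to bound the measure of the set of tuples $(\xi,\xi_0,\dots,\xi_{k+1})$ with $|Q(\xi-\xi_i)|\le\delta^\gamma$ for all $i$. The $\rho$-neighborhood of a $k$-plane has measure $\les\rho^{\nu-k}$. So we may assume that each $\xi_i$ is at distance at least $\delta^{\gamma/(2k+2)}$ from the affine span of the previous ones.

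The $k+1$ functions $Q(\xi-\xi_i)-Q(\xi-\xi_0)$ are affine in $\xi$. The least singular value of their linear part is $\gtrsim\delta^{\gamma/2}$. Thus $\xi$ is within $O(\delta^{\gamma/2})$ of a plane of dimension $N-k-1\le k$, and this set has measure $o(1)$.
\end{proof}

For $x=(x_0,x')\in\R\times\R^m$ and $e\in\R^m$, let $P_ex=x'-x_0e$. The next lemma is a version of Falconer's estimate \cite{Fa}.

\begin{lemma}\label{falc}
Let $0<\beta\le1$ and $m-\beta<\nu<m$. Let $\Theta$ be a $\nu$-measure on $\{e\in\R^m:|e|\les1\}$. Let $\mathfrak m$ be a measure of mass at most one on a bounded subset of $\R^{1+m}$, with $\mathfrak m(B_\rho)\le M\rho^{m+\beta}$ for $\rho\ge\delta$. Put $c_0=1-\frac{2m-\nu}{m+\beta}>0$. Then for $\rho\ge\delta$,
$$
\int(\mathfrak m\times\mathfrak m)\{|P_e(x-\tilde x)|\le\rho\}\,d\Theta(e)\les M^{1-c_0}\rho^m .
$$
\end{lemma}

\begin{proof}
After smoothing $\mathfrak m$ at scale $\delta$, we may assume the ball condition for all radii. By Plancherel's theorem, the left side is
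$$
\les\rho^m\iint_{|\zeta'|\le1/\delta}|\widehat{\mathfrak m}(-e\cdot\zeta',\zeta')|^2\,d\zeta'\,d\Theta(e).
$$
Since $\mathfrak m$ has bounded support, the integrand is $\lesssim\int|\widehat{\mathfrak m}(\zeta_0,\zeta')|^2\langle\zeta_0+e\cdot\zeta'\rangle^{-2}d\zeta_0$. The $\rho$-neighborhood of a hyperplane has $\Theta$-measure $\les\rho^{\nu-m+1}$. Therefore
$$
\int\langle\zeta_0+e\cdot\zeta'\rangle^{-2}d\Theta(e)\les|\zeta|^{-(\nu-m+1)}.
$$
We are left with $\rho^m$ times the energy $\iint|x-\tilde x|^{-(2m-\nu)}d\mathfrak m\,d\mathfrak m$. This energy is $\lesssim M^{1-c_0}$, because $\mathfrak m(B_\rho)\lesssim\min(1,M\rho^{m+\beta})$.
\end{proof}

We need some notation for random variables with at most $\delta^{-O(1)}$ values. Let $\iota(Y|Z)=-\log\PP(Y|Z)$, evaluated at the random outcome. Its mean is the entropy $H(Y|Z)$, and $I$ denotes mutual information. In statements about $\iota$, the errors $o(1)$ tend to zero in probability. We write $Y\preceq Z$ if, outside an event of probability $o(1)$, each value of $Z$ is compatible with $\les1$ values of $Y$.

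Besides the chain rule, we use three consequences of Markov's inequality.
\begin{itemize}
\item[(I1)] If $Y\preceq Z$, then $\iota(Y|Z)=o(1)$.
\item[(I2)] $\iota(Y|Z,Z')\le\iota(Y|Z)+o(1)$. Equality holds up to $o(1)$ if $I(Y;Z'|Z)=o(1)$.
\item[(I3)] If $\mathcal A$ is an event and $\mathbb E[1_{\mathcal A}\PP(Y,\mathcal A|Z)]\les\delta^a$, then $\iota(Y|Z)\ge a-o(1)$ on $\mathcal A$.
\end{itemize}
For (I2), note that $\PP(Y|Z)/\PP(Y|Z,Z')$ has mean at most one. For (I3), apply (I1) to $1_{\mathcal A}$.

For a vector $Y$, let $[Y]_\gamma$ be the dyadic cube of side about $\delta^\gamma$ which contains it, and let $[Y]=[Y]_1$. For $z=(w,y,t)\in\R^{N+2}$, put
$$
\Lambda(z,\xi)=w+y\cdot\xi+tQ(\xi),\qquad\pi_\xi z=\big(\Lambda(z,\xi),\nabla_\xi\Lambda(z,\xi)\big).
$$
The kernel of $\pi_\xi$ is spanned by $v_\xi=(Q(\xi),-\nabla Q(\xi),1)$, and
\begin{equation}\label{cross}
\Lambda(v_\xi,\xi_0)=Q(\xi_0-\xi).
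\end{equation}
Thus $Q(\xi_0-\xi)$ measures the angle between a ray of direction $v_\xi$ and a wave front $\Lambda(\cdot,\xi_0)=\text{const}$.

\begin{lemma}\label{proj}
Let $0\le\beta\le1$ and $\nu>k+1-\beta$. Let $z$ and $\xi$ be bounded random points of $\delta\Z^{N+2}$ and $\delta\Z^N$. Suppose that for every $\gamma\in[0,1]$,
\begin{itemize}
\item[(a)] $\iota([\xi]_\gamma\,|\,z)\ge\nu\gamma-o(1)$;
\item[(b)] $\iota([z]_\gamma\,|\,\xi,[\pi_\xi z])\ge\beta\gamma-o(1)$;
\item[(c)] $I(z;\xi)=o(1)$.
\end{itemize}
Then $H([\Lambda(z,\xi)]\,|\,\xi)\ge\beta-o(1)$. If $\beta>0$, then also
$$
H([\pi_\xi z]\,|\,\xi)\ge k+1+\beta-o(1).
$$
The same holds if everything is conditioned on a further variable, on which $Q$ may depend.
\end{lemma}

\begin{proof}
The further variable is simply carried along, so we omit it.

\emph{Step 1: a transverse direction.} Let $\xi_0$ be a copy of $\xi$ which is conditionally independent given $z$. Then
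\begin{equation}\label{indep}
I(z,\xi_0;\xi)=I(z,\xi;\xi_0)=I(z;\xi)=o(1).
\end{equation}
By monotonicity in $\gamma$, (a) holds uniformly in $\gamma$. So, after an event of probability $o(1)$ is removed, the law of $\xi$ given $z$ is a $\nu$-measure. By Lemma \ref{trans}, with probability $1-o(1)$,
\begin{equation}\label{good}
|Q(\xi-\xi_0)|\ges1 .
\end{equation}
Then \eqref{cross} shows that $z\preceq([\Lambda(z,\xi)],\xi,\xi_0,[\pi_{\xi_0}z])$. With \eqref{indep} and (b), this gives
\begin{equation}\label{one}
H\big([\Lambda(z,\xi)]\,\big|\,\xi,\xi_0,[\pi_{\xi_0}z]\big)\ge H\big(z\,\big|\,\xi_0,[\pi_{\xi_0}z]\big)-o(1)\ge\beta-o(1).
\end{equation}
The first assertion follows.

\emph{Step 2: projection along that direction.} Let $\beta>0$ and $m=k+1$. Decreasing $\nu$, we may assume that $\nu<m$. Let $L:\R^N\to\R^m$ be a uniformly distributed orthogonal projection, independent of everything else. Put
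$$
x=\big(\Lambda(z,\xi_0),\,L\nabla_\xi\Lambda(z,\xi_0)\big),\qquad e=\frac{L\nabla Q(\xi_0-\xi)}{Q(\xi_0-\xi)},\qquad Y=P_ex,
$$
with $e=0$ when \eqref{good} fails. When \eqref{good} holds, $Y$ is a linear function of $z$ of norm $\les1$ which vanishes on $v_{\xi_0}$ and on $v_\xi$. So, given $(\xi,\xi_0,L)$, we have both $[Y]\preceq[\pi_\xi z]$ and $[Y]\preceq[\pi_{\xi_0}z]$. By the chain rule and \eqref{one},
$$
H([\pi_\xi z]\,|\,\xi)\ge H([Y]\,|\,\xi,\xi_0,L)+\beta-o(1).
$$
From now on we condition everything on $(\xi_0,L)$. It remains to prove that $\iota([Y]\,|\,\xi)\ge m-o(1)$.

By \eqref{indep}, (b) and (c) are still valid. Also $[z]_\gamma\preceq([x]_\gamma,\xi,[\pi_\xi z])$, by \eqref{cross} and \eqref{good}. Hence
\begin{equation}\label{fiber}
\iota([x]_\gamma\,|\,\xi,[Y]_\gamma)\ge\iota([x]_\gamma\,|\,\xi,[\pi_\xi z])-o(1)\ge\beta\gamma-o(1).
\end{equation}

By (a) and (I2), the law of $\xi$ given $\xi_0$ is a $\nu$-measure, once an event of probability $o(1)$ is removed. The map $\zeta\mapsto\zeta/Q(\zeta)$ is an involution. It is therefore bi-Lipschitz, with constants $\les1$, on bounded sets where $|Q|\ges1$. Moreover $\PP\{|L\zeta|\le\rho\}\lesssim(\rho/|\zeta|)^m$, and $\nu<m$.

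It follows that two independent values of $e$, drawn from the restricted law, lie within $O(\delta^\gamma)$ of each other with probability $\les\delta^{\nu\gamma}$ on average over $L$. By (I3), $\iota([e]_\gamma)\ge\nu\gamma-o(1)$. In view of (c), there are an event $\mathcal A$ of probability $1-o(1)$ and a restriction $\Theta$ of the law of $\xi$ such that
\begin{equation}\label{prod}
\PP(z,\xi,\mathcal A)\les\PP(z)\Theta(\xi),
\end{equation}
and the image of $\Theta$ under $\xi\mapsto e$ is a $\nu$-measure.

\emph{Step 3: the projected measure is not concentrated.} Define
$$
D=\sup_{0\le\gamma\le1}\big((m+\beta)\gamma-\iota([x]_\gamma)\big)_+ .
$$
Fix $a\ge0$, and let $\mathfrak m$ be the law of $x$ restricted to $\{D\le a\}$. Then $\mathfrak m(B_\rho)\lesssim\delta^{-a}\rho^{m+\beta}$ for $\rho\ge\delta$. By \eqref{prod}, Lemma \ref{falc} and (I3), we have $\iota([Y]_\gamma|\xi)\ge m\gamma-(1-c_0)a-o(1)$ on $\{D\le a\}$. Letting $a$ run over an arbitrarily fine finite grid, we get
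\begin{equation}\label{Y}
\iota([Y]_\gamma\,|\,\xi)\ge m\gamma-(1-c_0)D-o(1).
\end{equation}
Add \eqref{fiber} and \eqref{Y}, and use $[Y]_\gamma\preceq([x]_\gamma,\xi)$ and (I2). This gives
$$
\iota([x]_\gamma)\ge(m+\beta)\gamma-(1-c_0)D-o(1).
$$
By monotonicity this is uniform in $\gamma$. Thus $D\le(1-c_0)D+o(1)$, so $D=o(1)$. Now \eqref{Y} with $\gamma=1$ completes the proof.
\end{proof}

\section{Transverse and tangential planks}

We return to Section \ref{appl}, and use the notation of Section \ref{sec3} with logarithms to the base $R$.

Choose $T_l\in\bT_l$ uniformly at random. For $j=l-1,\dots,0$, choose $T_j$ uniformly among the inputs of the block which has $T_{j+1}$ as an output. Let $z$ be the corner of $T_0$, and let $\xi$ be the center of the cap of $T_l$. The planks $T_i$ and $T_{i+1}$ lie in a bounded dilate of one block. Summing over $i<j$, we see that
\begin{equation}\label{near}
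(z,\xi)\text{ and }(z_{T_j},\xi)\text{ are }(r_j,r_j^{-1/2})\text{-close}.
\end{equation}
Also $\xi$ is within $O(r_j^{-1/2})$ of the cap of $T_j$.

\begin{definition}
Let $0\le\tau\le s\le S$. We write $t_s$ for the lattice interval of length $R^s$ containing the time of $z$, and $\Xi(\tau)$ for the lattice cube of side $R^{-\tau/2}$ containing $\xi$. The variable $U(s,\tau)$ consists of $\Xi(\tau)$ and the $(R^s,R^{-\tau/2})$-box which contains $z$ and has the center of $\Xi(\tau)$ as its direction. Finally $V=U(S,S)$.
\end{definition}

Up to $\les1$ choices, knowing $U(s,\tau)$ is the same as knowing $(z,\xi)$ up to $(R^s,R^{-\tau/2})$-closeness. In particular $U(s',\tau')\preceq U(s,\tau)$ if $s'\ge s$ and $\tau'\le\tau$.

\begin{lemma}\label{facts}
For $0\le a\le s\le S$ and $0\le\tau\le S$,
\begin{align}
H(\Xi(S)\,|\,z)&\ge\log\mu-o(1),\label{P1}\\
\iota\big(t_a\,|\,V,U(s,s)\big)&\ge\Gamma(s)-\Gamma(a)-o(1),\label{P2}\\
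H(V\,|\,U(S,\tau))&\le N(1-S)+(1+\tfrac N2)(S-\tau)-\log A^2+o(1).\label{P3}
\end{align}
These remain true after conditioning on any event of probability $\ges1$.
\end{lemma}

\begin{proof}
Every chain has probability
$$
\Big(\#\bT_l\prod_{j<l}M_jm_j\Big)^{-1}\approx\Big(\#\bT_0\prod_{j<l}\mu_jP_j\Big)^{-1}.
$$
At most $\prod P_j$ chains have a given $T_0$ and a given last cap. So each value of $(z,\Xi(S))$ has probability $\les(\mu\#\bT_0)^{-1}$, while $z$ takes at most $\#\bT_0$ values. This gives \eqref{P1}.

Given $T_j,\dots,T_l$, the time interval of $T_i$ takes any one value with probability at most $(M_i\cdots M_{j-1})^{-1}$. With \eqref{near}, (I1) and (I2), this gives \eqref{P2}. The bound \eqref{P3} follows from \eqref{near} and Lemma \ref{size}(b).

Conditioning on an event of probability $\ges1$ increases probabilities by a factor $\les1$. By Markov's inequality, it changes each $\iota$ by $o(1)$ with respect to the new law. So the same proofs apply.
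\end{proof}

Consider the variables $Y=(U(s,\tau),\Xi(\tau'))$ with parameters in a grid of mesh $1/J$. Pigeonhole the dyadic sizes of all the probabilities $\PP(Y)$, and condition on the resulting event, which has probability $\ges1$. After this,
\begin{equation}\label{unif}
\iota\big(\Xi(\tau')\,|\,U(s,\tau)\big)=H\big(\Xi(\tau')\,|\,U(s,\tau)\big)+o(1)
\end{equation}
for all parameters. The joint entropies of our variables are Lipschitz in the parameters, up to $o(1)$. We pass to a subsequence along which they converge, as do $\log\mu$ and $\log A$. Put
$$
E(s,\tau)=\lim H(V\,|\,U(s,\tau)),\qquad \mathcal N(s,\tau;h)=\lim H\big(\Xi(\tau+2h)\,|\,U(s,\tau)\big).
$$
So $E$ counts the long planks through a box, and $\mathcal N$ counts their directions at a finer angle. Note that
\begin{equation}\label{incr}
E(s+h,\tau)-E(s,\tau)=\lim I\big(V;U(s,\tau)\,|\,U(s+h,\tau)\big)\ge0 .
\end{equation}

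The first estimate is for the tangential case, in which a box sees few directions.

\begin{lemma}\label{tang}
Whenever the quantities are defined,
\begin{align*}
E(s+2h,\tau+2h)&\ge E(s,\tau)-\mathcal N(s,\tau;h),\\
E(s+h,\tau+2h)&\ge E(s,\tau)-\mathcal N(s,\tau;h)-h .
\end{align*}
\end{lemma}

\begin{proof}
For any $U$ and $U'$ we have $H(V|U)\le H(U'|U)+H(V|U')$. Fix $U(s,\tau)$ and $\Xi(\tau+2h)$. By \eqref{close}, there are then $\les1$ choices for $U(s+2h,\tau+2h)$, which has the same thickness in $w$ and is wider and longer. There are $\les R^h$ choices for $U(s+h,\tau+2h)$, which has the same width and is $R^h$ times thinner.
\end{proof}

We turn to the transverse case. Let $\tau\ge\e$. Since $S\le1-\e$, the error $\mathcal E$ of Lemma \ref{normal} is $O(R^{-\e/2})$ on each box $U(s,\tau)$.

\begin{lemma}\label{tran}
Let $\e\le\tau\le s<S$. Let $s$ be a Lebesgue point of $\Gamma'$, and put $\beta=\Gamma'(s)$. Suppose that $\mathcal N(s,\tau;h)\ge\nu h$ for all small $h>0$, where $\nu>k+1-\beta$. Then
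$$
\limsup_{h\to0^+}\frac{E(s+h,\tau)-E(s,\tau)}h\ge\beta .
$$
If $\beta>0$ and $2s-\tau\ge S$, the lower bound can be replaced by $k+1+\beta$.
\end{lemma}

\begin{proof}
Let $\beta^*$ be the claimed bound, and suppose that the upper limit is less than $\beta^*-2\eta$ for some $\eta>0$. For a large integer $L$, put $h=L^{-2}$, and consider $a=s+h,s+2h,\dots,s+Lh$. By \eqref{incr}, a fixed proportion of these $a$ satisfy
\begin{equation}\label{small}
E(a+h,\tau)-E(a,\tau)\le(\beta^*-\eta)h .
\end{equation}
The sum over $a$ of $\int_a^{a+h}|\Gamma'-\beta|$ is $o(Lh)$. By the chain rule,
$$
\sum_aI\big(\Xi(\tau+2h);U(a,\tau)\,|\,U(a+h,\tau)\big)\le H\big(\Xi(\tau+2h)\,|\,\Xi(\tau)\big)+o(1)\le Nh+o(1).
$$
So we can choose $a$ satisfying \eqref{small} for which both this mutual information and this integral are $o(h)$ as $L\to\infty$. For each $L$, take $R$ so far along our sequence that all the errors below are $o(h)$, and put $\delta=R^{-h}$.

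Condition on $W=U(a+h,\tau)$. Let $(z',\xi')$ be the normalized variables of this box, rounded to the $\delta$-lattice. For large $L$ we have $\mathcal E=O(\delta)$. Given $W$, and up to $\les1$ choices, $[z']_\gamma$ is the same variable as $U(a+h-\gamma h,\tau)$, and $[\xi']_\gamma$ is the same as $\Xi(\tau+2\gamma h)$. We check the hypotheses of Lemma \ref{proj}; its logarithms are ours divided by $h$.

Hypothesis (c) holds by the choice of $a$. Hypothesis (a) follows from \eqref{unif}, since $\mathcal N(a,\tau;\gamma h)\ge\mathcal N(s,\tau;\gamma h)\ge\nu\gamma h$. For (b), note that by \eqref{close} the box $U(a+h,a+h)$ determines $\xi'$ and $\pi_{\xi'}z'$ up to errors $\les R^{-(a+h-\tau)/2}+\delta\le2\delta$. Also $[z']_\gamma$ determines $t_{a+h-\gamma h}$, up to $O(1)$ choices. So (b) follows from \eqref{P2} and the choice of $a$.

By \eqref{close} again, $V$ determines $\xi'$ and $\Lambda(z',\xi')$ up to errors $\les\delta$. Therefore Lemma \ref{proj} gives
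$$
I\big(V;U(a,\tau)\,|\,W\big)\ge H\big([\Lambda(z',\xi')]\,|\,\xi',W\big)-o(h)\ge\beta h-o(h).
$$
Furthermore $V$ determines $\nabla_\xi\Lambda(z',\xi')$ up to an error $\les R^{S/2-(a+h-\tau/2)}+\delta$. If $2s-\tau\ge S$, this is $\les\delta$. We may then replace $\Lambda(z',\xi')$ by $\pi_{\xi'}z'$, and for $\beta>0$ we obtain the lower bound $(k+1+\beta)h-o(h)$. In each case \eqref{incr} contradicts \eqref{small}.
\end{proof}

When $\beta=0$ we use a bush argument instead.

\begin{lemma}\label{bush}
Let $\tau\ge\e$, $2s-\tau\ge S$ and $s<s+h\le S$. If $\Gamma(a)<\Gamma(s+h)$ for all $a<s+h$, then
$$
E(s+h,\tau)-E(s,\tau)\ge\mathcal N(s,\tau;h).
$$
\end{lemma}

\begin{proof}
Write $U=U(s,\tau)$, $W=U(s+h,\tau)$ and $\Xi=\Xi(\tau+2h)$. Let $(\tilde z,\tilde\xi)$ be a copy of $(z,\xi)$ which is conditionally independent given $(V,W)$, and let $\tilde U$ be the corresponding copy of $U$. Fix $0<\eta<\min(h,\e/2)$, and use the normalized variables of $W$. By \eqref{P2}, $|t'-\tilde t'|\ge R^{-\eta}$ with probability $1-o(1)$.

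The two points have the same $V$. So the gradient of
$$
(\Lambda+\mathcal E)(z',\cdot)-(\Lambda+\mathcal E)(\tilde z',\cdot)
$$
at $\xi'$ is $\les R^{S/2-(s+h-\tau/2)}\le R^{-h}$. This bound persists if $z'$ and $\tilde z'$ are replaced by fixed points of $U$ and $\tilde U$. The Hessian of this function is $(t'-\tilde t')\nabla^2Q+O(R^{-\e/2})$. Thus $U$ and $\tilde U$ confine $\xi'$ to a ball of radius $\les R^{\eta-h}$. As $\eta$ is arbitrary, $H(\Xi|U,\tilde U)=o(1)$.

Since $\Xi\preceq V$, it follows that
\begin{align*}
H(U|W)&\ge H(\Xi\,|\,\tilde U,W)+H(U\,|\,\Xi,\tilde U,W)-o(1)\\
&\ge\mathcal N(s,\tau;h)+H(U\,|\,V,W)-o(1).
\end{align*}
Now use \eqref{incr}.
\end{proof}

\section{Extremal contributions}\label{sec5}

In this section we prove Proposition \ref{main}. If $S\le\e$, it follows from $\mu\les R^{NS/2}$ and Lemma \ref{size}(b) for a single plank. So let $S>\e$.

Take an open set $O$ of measure less than $\e$ which contains every point of $[0,S]$ that is not a Lebesgue point of $\Gamma'$. Put
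$$
b=1-\Gamma'+2\e+(k+2)1_O .
$$
On the triangle $\e\le\tau\le s\le S$, define the continuous function
$$
\Delta(s,\tau)=E(s,\tau)-(s-\tau)-\frac k2(S-\tau)-\frac{N-k}2(2s-\tau-S)_+-\int_s^Sb .
$$
The line $2s-\tau=S$ consists of the boxes which have the same width as $V$. We claim that $\Delta$ attains its maximum only on the side $s=S$. Suppose instead that it has a maximum at $(s,\tau)$ with $s<S$.

If $s\in O$, then $\Delta(s+h,\tau)>\Delta(s,\tau)$ for small $h$, by \eqref{incr} and $N-k\le k+1$. So $s$ is a Lebesgue point of $\Gamma'$. With $\beta=\Gamma'(s)$,
\begin{equation}\label{b}
\int_s^{s+h}b\ge(1-\beta+\e)h\qquad\text{for small }h>0 .
\end{equation}

\subsection{Narrow boxes}
Suppose that $2s-\tau<S$, and let $h$ be small. The inequality $\Delta(s+2h,\tau+2h)\le\Delta(s,\tau)$ and Lemma \ref{tang} give
$$
\mathcal N(s,\tau;h)\ge kh+\int_s^{s+2h}b\ge(k+1-\beta+\e)h .
$$
The inequality $\Delta(s+h,\tau)\le\Delta(s,\tau)$ gives
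$$
E(s+h,\tau)-E(s,\tau)\le h-\int_s^{s+h}b\le(\beta-\e)h .
$$
These two bounds contradict Lemma \ref{tran}.

\subsection{Wide boxes}
Suppose that $2s-\tau\ge S$. For $0<h\le S-s$, the points $(s+h,\tau+2h)$ and $(s+h,\tau)$ lie in the triangle. Comparing $\Delta$ at these points with $\Delta(s,\tau)$, and using Lemma \ref{tang}, we get
\begin{equation}\label{wide}
\mathcal N(s,\tau;h)\ge kh+\int_s^{s+h}b,\qquad E(s+h,\tau)-E(s,\tau)\le(k+2)h-\int_s^{s+h}b .
\end{equation}
If $\beta>0$, then \eqref{b} and \eqref{wide} contradict the second part of Lemma \ref{tran}.

If $\beta=0$, then by \eqref{ends} there is a smallest $h\in(0,S-s]$ with $\Gamma(s+h)-\Gamma(s)=\e h$. For this $h$ we have $\Gamma(a)<\Gamma(s+h)$ for all $a<s+h$, and $\int_s^{s+h}b\ge(1+\e)h$. Lemma \ref{bush} and \eqref{wide} then give $(k+1+\e)h\le(k+1-\e)h$, which is absurd. The claim is proved.

\subsection{The longest boxes}
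On the side $s=S$, \eqref{P3} gives
$$
\Delta(S,\tau)=E(S,\tau)-(1+\tfrac N2)(S-\tau)\le N(1-S)-\lim\log A^2 .
$$
By the claim, $\Delta(\e,\e)$ obeys the same bound. On the other hand, \eqref{P1} gives $E(\e,\e)\ge\lim\log\mu-N\e/2$. Hence
$$
\Delta(\e,\e)\ge\lim\log\mu-\frac k2S-\big(S-\Gamma(S)\big)-C\e .
$$
Combining the two bounds proves Proposition \ref{main}, and with it Theorem \ref{thm1}.

\end{document}
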